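\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lie}{\mathcal{L}}

\title{Flat coordinates for an arbitrary tensor field or $G$-structure:\\ existence and optimal regularity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how regular the flat coordinates of a tensor field of any type, or of any $G$-structure, can be chosen. A condition on a finite jet is necessary and sufficient for their existence, already when the structure has finite, large enough, H\"older regularity. The number of derivatives gained or lost is exactly that of a linear system with constant coefficients. A full derivative is gained if and only if a constant rank condition holds, and in general the loss can be arbitrarily large. Moreover, a smooth structure with flat coordinates of class $C^{1,\alpha}$, $\alpha>1/3$, has smooth ones.
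\end{abstract}

{\small\tableofcontents}

\section{Introduction.}

The question whether a given tensor field has constant components in some local coordinates goes back to Riemann, who answered it for metrics. Darboux answered it for symplectic forms, and Newlander and Nirenberg for almost complex structures. In these three cases, and also for volume forms, a tensor of H\"older class $C^r$ which passes the test has flat coordinates of class $C^{r+1}$, see \cite{CH,BD,Mal,DM}.

Bandyopadhyay, Dacorogna, Matveev and Troyanov \cite{BDMT} found the flatness criterion for every bilinear form, and made the regularity of the coordinates a second theme of their paper. They showed that a derivative is still gained for degenerate metrics, but not for all bilinear forms. Their general construction loses three derivatives, which they did not expect to be optimal. Criteria for several other types of smooth tensors are given in \cite{DPT}. Sharp regularity is known for some further particular structures, such as the elliptic and the complex Frobenius ones \cite{Street,Yao}. For differential forms see \cite{CDK}, where the degrees between $3$ and $n-2$ are treated only in special cases.

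\medskip

Here we treat both existence and regularity for all tensor fields at once, and indeed for all $G$-structures, where $G\subset\GL_n(\R)$ is any Lie subgroup. The answer depends only on the Lie algebra $\g$ of $G$, through the constant coefficient operator
$$
DX=\nabla X \bmod \g
$$
acting on vector fields. We attach to $\g$ an integer $k$ and a threshold $r_0$. A structure of class $C^r$, with $r>r_0$ not an integer, has flat coordinates if and only if its $k$-jet at each point is that of a flat structure. Our main result is that such coordinates can always be found in the H\"older--Zygmund class $\Lambda^{r+\gamma}$ \emph{if and only if} the linear system $DX=f$ can be solved with a gain of $\gamma$ derivatives. The nonlinearity thus costs nothing, not even an $\varepsilon$.

In particular, $\gamma=1$ is possible exactly when the dimension of $\{a\in\R^n : a\otimes\xi\in\g\}$ is the same for all covectors $\xi\neq0$. This one condition accounts for all the cases of full gain listed above. On the other hand, a field of endomorphisms of the plane may lose a derivative, and in dimension $n$ as many as $n-3$ derivatives may be lost.

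\medskip

For $C^\infty$ structures the existence statement is not new. Guillemin \cite{Gui} constructed the formal obstructions to flatness, and the theorem that their vanishing is sufficient is the outcome of work of Buttin, Molino, Pollack, Goldschmidt and Spencer \cite{BM,Pol,GS,Mol}; see the survey \cite{Gol}. Those proofs rest on the structure theory of transitive Lie pseudogroups. They are long, and the recent paper \cite{LIL} still states the theorem as a conjecture and reports a debate about its status. We obtain a short independent proof along the way. We know of no earlier version for general $G$ in finite regularity, sharp or not.

\medskip

The plan is the following. Section \ref{sec:lin} fixes the setting and collects the linear facts. Section \ref{sec:ex} constructs flat coordinates with a bounded loss of derivatives (Theorem \ref{thm:ex}). Section \ref{sec:opt} contains the main result (Theorem \ref{thm:main}), the criterion for a full gain (Theorem \ref{thm:rank}) and the examples. In Section \ref{sec:low} we show that flat coordinates of class $C^{1,\alpha}$ with $\alpha>1/3$ force all obstructions to vanish, however high their order (Theorem \ref{thm:low}). Section \ref{sec:out} discusses the origin of the methods and what remains open.

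Everything is local. Apart from standard facts, the only result we quote is a division theorem of H\"ormander, stated in the proof of Lemma \ref{lem:lin}.

\section{The linearized equation.}\label{sec:lin}

\subsection{Tensor fields and $G$-structures.}

A \emph{$G$-structure} on a domain $U\subset\R^n$ is a field of coframes given up to left multiplication by elements of $G$, that is, a map $T:U\to G\backslash\GL_n(\R)$. We write $z\cdot A$ for the right action of $\GL_n(\R)$ on this quotient, and $\tau$ for the class of the identity matrix $I$. The pullback of $T$ by a diffeomorphism $\varphi$ is
$$
\varphi^*T=(T\circ\varphi)\cdot\nabla\varphi .
$$
A coordinate system $\psi$ is \emph{flat} for $T$ if $\psi^*\tau=T$.

Tensor fields are a special case. Let $\tau$ be a constant tensor, or a finite list of constant tensors of any types, and let $G$ be its stabilizer. The orbit of $\tau$ is an embedded submanifold, which we identify with $G\backslash\GL_n(\R)$. A tensor field on a connected domain can be locally constant only if its values lie in one such orbit. It is then a $G$-structure, and its components are constant in a coordinate system if and only if that system is flat up to a linear change.

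After a linear change of coordinates, $T$ equals $\tau$ at any chosen point. We identify a neighbourhood of $\tau$ with an open subset of $\gl_n/\g$ in such a way that $\tau=0$ and
\begin{equation}\label{eq:action}
z\cdot(I+L)=z+[L]+F(z,L)L,\qquad F\text{ smooth},\quad F(0,0)=0,
\end{equation}
where $[L]$ is the class of $L$ modulo $\g$. Only this local action is used below. If $G$ is not closed, one may therefore read $G\backslash\GL_n(\R)$ as the manifold of plaques of the cosets near $I$.

The Lie derivative of $T$ along a vector field $X$ is
$$
\Lie_XT=X\cdot\nabla T+b(T)\nabla X,\qquad\text{where } b(z)L=[L]+F(z,0)L .
$$
In particular $\Lie_X\tau=[\nabla X]=DX$. The symbol of $D$ is $D(\xi)a=[a\otimes\xi]$. The polynomial row vectors $q(\xi)$ with $q(\xi)D(\xi)=0$ form a finitely generated graded module. Choose homogeneous generators, let $Q$ be the differential operator having them as rows, and let $k\ge1$ be a bound for their degrees. Thus $QD=0$. For Riemannian metrics $Q$ is the linearized curvature and $k=2$. For symplectic forms it is the exterior derivative and $k=1$.

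We call $T$ \emph{$k$-flat at $x$} if it has the same $k$-jet at $x$ as $\psi^*\tau$ for some smooth local diffeomorphism $\psi$. We call it \emph{$k$-flat} if this holds at every point. The property is invariant under diffeomorphisms of class $C^{k+1}$, and it is necessary for the existence of flat coordinates of that class.

\begin{lemma}\label{lem:quad}
There is a constant $K$ such that, if $T$ is $k$-flat at $x$ and its $k$-jet $j^k_xT$ is small enough, then $|QT(x)|\le K|j^k_xT|^2$.
\end{lemma}

\begin{proof}
Take $x=0$. The $(k+1)$-jets of diffeomorphisms tangent to the identity form a real algebraic group. It acts polynomially on the $k$-jets with value $\tau$, and the flat ones among these form the orbit of $0$. This orbit is an embedded submanifold. The other flat jets near $0$ are obtained from it by the linear changes $A(z)$, where $A$ is a smooth local section with $A(0)=I$ and $\tau\cdot A(z)=z$. So the flat $k$-jets form a submanifold near $0$, whose tangent vectors at $0$ are jets of fields $DX$. The linear function $j^k_0T\mapsto QT(0)$ vanishes on these vectors, hence it vanishes to second order on the submanifold.
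\end{proof}

\subsection{Notation and elementary estimates.}

We write $B(\rho)$ for the closed ball of radius $\rho$ about $0$, $1_B$ for the indicator function of $B$, and $\|\cdot\|_t$ for the $C^t$ norm, which is a H\"older norm if $t$ is not an integer. The H\"older--Zygmund space $\Lambda^t=B^t_{\infty,\infty}$ is defined for all real $t$ and equals $C^t$ when $t>0$ is not an integer. For the usual interpolation, product and composition inequalities we refer to \cite[Appendix A]{H2} and \cite[Chapter 13]{Tay}.

Fix a smooth even function $\eta$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_\mu$ be the Fourier multiplier $\eta(\xi/\mu)$, and put
$$
\Delta_\mu=S_\mu-S_{\mu/2},\qquad \widetilde\Delta_\mu=S_{2\mu}-S_{\mu/4},\qquad\text{so that }\widetilde\Delta_\mu\Delta_\mu=\Delta_\mu .
$$
In sums, $\mu$ runs over powers of $2$. For a family of smooth functions we write
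$$
u=O_\mu(a)\quad\text{if}\quad \|u\|_t\le K_t\,a\,\mu^t\ \text{ for all } t\ge0,
$$
with constants $K_t$ that are uniform in the family. In the variable $\mu x$ these are uniform $C^\infty$ bounds. They therefore behave in the obvious way under products, Taylor expansions, and pullbacks by maps $\varphi$ with $\nabla\varphi=O_\mu(1)$. The symbol $\mu^{-\infty}$ stands for an arbitrary negative power of $\mu$. We use three facts repeatedly.

\begin{enumerate}[(F1)]
\item If $t>0$ and $u_\mu=O_\mu(\mu^{-t})$, then $\sum u_\mu\in\Lambda^t$. Conversely, $\Delta_\mu u$ and $\widetilde\Delta_\mu u$ are $O_\mu(\mu^{-t}\|u\|_{\Lambda^t})$.

\item Let $u$ be a sum of derivatives, of bounded order, of functions bounded by $a$. If $u$ vanishes inside a ball, then $S_\mu u=O_\mu(a\mu^{-\infty})$ at the points of the ball whose distance from the boundary is at least $\mu^{-1/2}$. Indeed, the kernel of $S_\mu$ decreases rapidly.

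\item Let $s=m+\alpha$, with $m$ an integer and $0<\alpha<1$. Suppose that on a ball $B$ we have $|\nabla^mf(x)-\nabla^mf(y)|\le\omega|x-y|^\alpha$ whenever $|x-y|\le1/\mu$. Then, at the same points as in (F2) and up to errors $O_\mu(\mu^{-\infty}\|f\|_m)$,
$$
|f-S_\mu(1_Bf)|\lesssim\omega\mu^{-s},\qquad
|\nabla^{m+1}S_\mu(1_Bf)|\lesssim\omega\mu^{1-\alpha},\qquad
\Delta_\mu(1_Bf)=O_\mu(\omega\mu^{-s}).
$$
Indeed, $S_\mu$ fixes polynomials, so we may subtract the Taylor polynomial of degree $m$ at the point considered. At distance $h$ the remainder is $\lesssim\omega h^s(1+\mu h)$.
\end{enumerate}

\begin{lemma}\label{lem:comp}
Let $p\ge2$, and let $\lambda_j\geq1$ satisfy $\lambda_{j+1}\ge2\lambda_j$. Let $Z_j=O_{\lambda_j}(\lambda_j^{-p})$, $j\ge J$, be vector fields on $\R^n$ with $\sum\|Z_j\|_1$ small. Then the diffeomorphisms
$$
\chi_j=(\id+Z_J)\circ\dots\circ(\id+Z_{j-1})
$$
are $C^1$-close to the identity, and $\nabla\chi_j$ and $\nabla(\chi_j^{-1})$ are $O_{\lambda_{j-1}}(1)$. The maps $\chi_j-\id$ are bounded in $\Lambda^p$, and $\chi_j$ converges in $C^1$ to a diffeomorphism of class $\Lambda^p$.
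\end{lemma}

\begin{proof}
Fix an integer $t$ and put $n_j=\max_{i\le t}\lambda_{j-1}^{-i}\|\nabla^{i+1}\chi_j\|_0$. In the variable $\lambda_jx$, the map $\id+Z_j$ differs from the identity by $O(\lambda_j^{1-p})$ in every $C^i$ norm. The chain rule gives $n_{j+1}\le(1+K_t\lambda_j^{1-p})n_j$, so $n_j$ is bounded. The bounds for the inverse follow in the variable $\lambda_{j-1}x$. Finally $\chi_{j+1}-\chi_j=\chi_j\circ(\id+Z_j)-\chi_j=O_{\lambda_j}(\lambda_j^{-p})$, and we apply (F1).
\end{proof}

\subsection{Solvability and gain of derivatives.}

The next lemma is a form of the theorem of Ehrenpreis, Malgrange and Palamodov.

\begin{lemma}\label{lem:lin}
There are an integer $N$ and a constant $K$, depending only on $\g$, with the following property. For $1/2\le\rho\le1$ and every smooth $a:B(\rho)\to\gl_n/\g$, there is a smooth vector field $W$ on $B(\rho)$ such that
$$
\|W\|_0\le K\|a\|_N,\qquad \|DW-a\|_0\le K\|Qa\|_N .
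$$
\end{lemma}

\begin{proof}
By homogeneity we may assume $\rho=1$; put $B=B(1)$. Let $P$ be any matrix of constant coefficient operators, and let the rows of $P_1$ generate the relations between the rows of $P$. We first recall why the range of $P$ on $C^\infty(B)$ is the kernel of $P_1$.

Let $\mathcal O$ be the space of entire functions on $\mathbb C^n$. The Fourier transform identifies the dual of $C^\infty(B)$ with the subspace $\mathcal A$ of functions that are $O((1+|\zeta|)^me^{|\operatorname{Im}\zeta|})$ for some $m$. Theorem 7.6.11 of \cite{H1} states the following. If $R$ is a polynomial matrix and $\Phi$ is a plurisubharmonic function with bounded oscillation on unit balls, then for every entire vector $u$ there is an entire vector $v$ with $Rv=Ru$ and
$$
\int|v|^2e^{-\Phi}(1+|\zeta|^2)^{-M}\le K\int|Ru|^2e^{-\Phi},
$$
where $M$ and $K$ do not depend on $u$. Taking $\Phi=2|\operatorname{Im}\zeta|+m\log(1+|\zeta|^2)$ we get $R\mathcal O\cap\mathcal A=R\mathcal A$. Since $R\mathcal O$ is closed under locally uniform convergence, the transpose $P^t$ has closed range. So does $P$, because $C^\infty(B)$ is a reflexive Fr\'echet space. Since $\mathcal O$ is flat over the polynomials, $\ker P^t=\operatorname{im}P_1^t$ on $\mathcal O$, and hence on $\mathcal A$. Passing to annihilators gives $\operatorname{im}P=\ker P_1$.

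By the open mapping theorem, for each $m$ there is $m'$ such that every $f$ in the range of $P$ has a preimage whose $C^m$ norm is at most $K\|f\|_{m'}$. Let $m_1$ be this index for $P=D$ and $m=0$, and let $m_2$ be the index for $P=Q$ and $m=m_1$. Choose $a'$ with $Qa'=Qa$ and $\|a'\|_{m_1}\le K\|Qa\|_{m_2}$. Then choose $W$ with $DW=a-a'$ and $\|W\|_0\le K\|a-a'\|_{m_1}$. The lemma holds with $N=m_1+m_2+k$.
\end{proof}

We say that a real number $\gamma\le1$ is a \emph{gain} of $\g$ if the following holds for all $r\in\R$:
\begin{equation}\label{eq:gain}
\parbox{0.82\textwidth}{if $Y$ is a distributional vector field with $DY\in\Lambda^r$ near $0$, then $DY=DX$ near $0$ for some vector field $X\in\Lambda^{r+\gamma}$.}
\end{equation}
A negative gain is a loss of derivatives.

\begin{lemma}\label{lem:gain}
If \eqref{eq:gain} holds for one $r$, then it holds for all $r$. The number $-N-2$ is a gain.
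\end{lemma}

\begin{proof}
Assume \eqref{eq:gain} for $r$. Let $Y$ have compact support, with $DY\in\Lambda^{r'}$ near $0$. The multiplier $\Pi=(1+|\xi|^2)^{(r'-r)/2}$ and its inverse are pseudolocal and commute with $D$, so $D\Pi Y\in\Lambda^r$ near $0$. Hence $\Pi Y=X+H$, where $X\in\Lambda^{r+\gamma}$ has compact support and $DH=0$ near $0$. Now $\Pi^{-1}X\in\Lambda^{r'+\gamma}$. The remainder $DY-D\Pi^{-1}X=\Pi^{-1}DH$ is smooth near $0$ and annihilated by $Q$. By Lemma \ref{lem:lin} it equals $DW$ near $0$ for a smooth $W$.

For the second claim take $r=N+2$, so that $f=DY$ is of class $C^{N+1}$. The mollifications $f_\nu$ of $f$ at scale $2^{-\nu}$ satisfy $Qf_\nu=0$ and $\|f_{\nu+1}-f_\nu\|_N\lesssim2^{-\nu}$ on a fixed ball. Applying Lemma \ref{lem:lin} to these differences and summing, we find a continuous solution of $DX=f$. It belongs to $\Lambda^0$.
\end{proof}

From now on $c$ denotes positive numbers that depend only on $k$ and $N$ and may change from line to line. Only finitely many occur, and $r_0$ is taken large compared with all of them. The constants implied by $\lesssim$ and $O$ may depend on the regularity exponents, but never on the step of an iteration.

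\section{Existence of flat coordinates in finite regularity.}\label{sec:ex}

\begin{theorem}\label{thm:ex}
Let $r>r_0$ be non-integer and let $T$ be a $k$-flat $G$-structure of class $C^r$. Then $T$ has flat coordinates of class $C^{r-N-1}$ near every point. If $T$ is smooth, they can be chosen smooth.
\end{theorem}

\begin{proof}
We work near $0$ and assume $T(0)=\tau$. The field $T(\varepsilon x)$ is again $k$-flat. If $\psi$ is flat for it, then $\varepsilon\psi(x/\varepsilon)$ is flat for $T$. So we may assume that $T$ is defined on $B(1)$ and that $\|T\|_r$ is as small as we wish.

Fix a large integer $J$, and for $j\ge J$ put
$$
\lambda_j=2^{j^2},\qquad \rho_J=1,\qquad \rho_{j+1}=\rho_j-3\lambda_j^{-1/2}\ge\tfrac12,\qquad B_j=B(\rho_j).
$$
Note that $\lambda_{j+1}/\lambda_j$ tends to infinity, but more slowly than any power of $\lambda_j$. Starting from $f_J=T$, we construct smooth diffeomorphisms $\Theta_j=\id+Y_j$ and $k$-flat structures $f_{j+1}=\Theta_j^*f_j$ on $B_{j+1}$.

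Let $s=m+\alpha\ge r$, with $m$ an integer and $0<\alpha<1$, be any exponent such that $T\in C^s$. Set
$$
\omega_j(h)=\sup_{\substack{x,y\in B_j\\ 0<|x-y|\le h}}\frac{|\nabla^mf_j(x)-\nabla^mf_j(y)|}{|x-y|^\alpha},
\qquad
A_j=A_j(s)=\lambda_j^{s-1}\|f_j\|_0+\omega_j(1/\lambda_j).
$$
The induction hypothesis is that $A_i(r)\le1$ for $J\le i\le j$. The construction does not depend on $s$. Each estimate below is available both for $s$ and for $r$, and in a product of two small factors we use one of each.

\medskip

\emph{One step of the iteration.} Write $\lambda=\lambda_j$. Interpolation on balls of radius $1/\lambda$ gives
\begin{equation}\label{eq:f}
\|f_j\|_t\lesssim A_j\lambda^{t+1-s}\qquad(0\le t\le s).
\end{equation}
By Lemma \ref{lem:quad} we get $\|Qf_j\|_0\lesssim A_j\lambda^{c-r-s}$. Put
$$
a_j=S_\lambda(1_{B_j}f_j),\qquad B'=B(\rho_j-\lambda^{-1/2}),\qquad B''=B(\rho_j-2\lambda^{-1/2}).
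$$
Then $a_j=O_\lambda(A_j\lambda^{1-s})$. Since $Q$ commutes with $S_\lambda$, (F2) gives $Qa_j=O_\lambda(A_j\lambda^{c-r-s})$ on $B'$. Let $W$ be the field given by Lemma \ref{lem:lin} for $a_j$ on $B'$, and define
$$
Y_j=-S_{2\lambda}(1_{B'}W).
$$
As $S_{2\lambda}a_j=a_j$, we have $DY_j+a_j=S_{2\lambda}\big(a_j-D(1_{B'}W)\big)$. Lemma \ref{lem:lin} and (F2) now give
\begin{equation}\label{eq:Y}
Y_j=O_\lambda(A_j\lambda^{N+1-s})\ \text{ on }\R^n,\qquad
DY_j+a_j=O_\lambda(A_j\lambda^{c-r-s})\ \text{ on }B''.
\end{equation}
Take $s=r$ here. For $J$ large we see that $\Theta_j$ maps $B_{j+1}$ into $B''$ and that $\sum_{i\le j}\|Y_i\|_1$ is small.

By \eqref{eq:action},
$$
f_{j+1}=f_j\circ\Theta_j+DY_j+F(f_j\circ\Theta_j,\nabla Y_j)\nabla Y_j .
$$
In the variable $\lambda x$, the factor $F(\dots)$ has $C^s$ norm $\lesssim A_j\lambda^{c-s}$, because $F(0,0)=0$. The factor $\nabla Y_j$ has $C^s$ norm $\lesssim\lambda^{c-r}$. Therefore
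\begin{equation}\label{eq:step}
f_{j+1}=f_j\circ\Theta_j-a_j+e_j,\qquad \|e_j\|_t\lesssim A_j\lambda^{t+c-r-s}\quad(0\le t\le s).
\end{equation}
Since $\|f_j\circ\Theta_j-f_j\|_0\lesssim\|f_j\|_1\|Y_j\|_0$, we also have, on $B_{j+1}$,
\begin{equation}\label{eq:tele}
\|f_{j+1}-f_j-DY_j\|_0\lesssim A_j\lambda^{c-r-s}.
\end{equation}
Next, (F3) gives $|f_j-a_j|\lesssim A_j\lambda^{-s}$ and $|\nabla^{m+1}a_j|\lesssim A_j\lambda^{1-\alpha}$ on $B''$. The first of these bounds, with \eqref{eq:Y} and \eqref{eq:tele}, yields
\begin{equation}\label{eq:low}
\|f_{j+1}\|_0\lesssim A_j\lambda_j^{-s}.
\end{equation}

\medskip

\emph{The highest derivatives.} Differentiate \eqref{eq:step} $m$ times. Every term of $\nabla^m(f_j\circ\Theta_j)-(\nabla^mf_j)\circ\Theta_j$ contains a derivative of $Y_j$. So \eqref{eq:f} and \eqref{eq:Y} give
$$
\nabla^mf_{j+1}=(\nabla^mf_j)\circ\Theta_j-\nabla^ma_j+e_j',\qquad \|e_j'\|_\alpha\lesssim A_j\lambda_j^{c-r}.
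$$
We iterate this identity back to $f_J=T$. All compositions $\Theta_i\circ\dots\circ\Theta_j$ have Lipschitz constant at most $2$, and $\nabla^ma_i$ has Lipschitz constant $\lesssim A_i\lambda_i^{1-\alpha}$ on $B_{i+1}$. Hence
\begin{equation}\label{eq:high}
\omega_{j+1}(h)\lesssim\|T\|_s+\sum_{i=J}^jA_i\left(\lambda_i^{c-r}+(\lambda_ih)^{1-\alpha}\right).
\end{equation}

\medskip

\emph{Convergence.} By \eqref{eq:low} and \eqref{eq:high},
$$
A_{j+1}\le K\|T\|_s+K\sum_{i=J}^j\varepsilon_iA_i,\qquad
\varepsilon_i=\lambda_i^{c-r}+(\lambda_i/\lambda_{i+1})^{1-\alpha}+\lambda_{i+1}^{s-1}\lambda_i^{-s}.
$$
The series $\sum\varepsilon_i$ converges. The discrete Gronwall inequality gives $A_{j+1}\le K'\|T\|_s$, where $K'$ depends on $s$ and $J$ but not on $j$. For $s=r$ and $\|T\|_r$ small, this closes the induction.

It follows that $A_j(s)$ is bounded for every admissible $s$. By \eqref{eq:Y} and Lemma \ref{lem:comp}, the maps $\varphi_j=\Theta_J\circ\dots\circ\Theta_{j-1}$ converge in $C^1$ to a diffeomorphism $\varphi$ of class $C^{s-N-1}$, close to the identity. On $B(1/2)$ we have $\varphi^*T=\lim f_j=\tau$. So $\psi=\varphi^{-1}$ is a flat coordinate system near $0$.
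\end{proof}

\section{On the optimal regularity of flat coordinates.}\label{sec:opt}

\subsection{The nonlinear and the linear problem have the same gain.}

We come to the main result.

\begin{theorem}\label{thm:main}
Let $r>r_0$ be non-integer and let $-N-2\le\gamma\le1$. The following are equivalent.
\begin{enumerate}[(a)]
\item Every $k$-flat $G$-structure of class $C^r$ has flat coordinates of class $\Lambda^{r+\gamma}$ near every point.
\item The number $\gamma$ is a gain of $\g$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof that (b) implies (a)]
We keep the notation of the previous proof, with $s=r$, and put $\psi_j=\varphi_j^{-1}$. The idea is to add up the corrections $Y_j$, to apply (b) once to their sum, and to cut the solution into new corrections.

\medskip

\emph{Step 1. The field $Y=\sum_{j\ge J}Y_j$ satisfies $DY\in C^r$ on $B(1/3)$.} Summing \eqref{eq:tele}, we find
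\begin{equation}\label{eq:tail}
\Big\|f_j+\sum_{i\ge j}DY_i\Big\|_0\lesssim\lambda_j^{c-2r}\qquad\text{on }B(1/2).
\end{equation}
The spectrum of $Y_i$ lies in $|\xi|\le4\lambda_i$. If $j>J$ and $8\lambda_{j-1}\le\mu<8\lambda_j$, then $\Delta_\mu Y_i=0$ for $i<j$. Moreover $\omega_j(1/\mu)\lesssim1$ by \eqref{eq:high}. So \eqref{eq:tail}, (F2) and (F3) give
$$
\Delta_\mu DY=-\Delta_\mu(1_{B_j}f_j)+O_\mu(\mu^{c-2r})=O_\mu(\mu^{-r})\qquad\text{on }B(1/3),
$$
and we conclude by (F1).

\medskip

\emph{Step 2. The new corrections.} For $i<j$ we have $S_{\lambda_j}Y_i=Y_i$. By \eqref{eq:tail}, (F2) and \eqref{eq:Y}, on $B(1/3)$,
\begin{equation}\label{eq:partial}
S_{\lambda_j}DY=\sum_{i<j}DY_i-a_j+O_{\lambda_j}(\lambda_j^{c-2r})=\sum_{i\le j}DY_i+O_{\lambda_j}(\lambda_j^{c-2r}).
\end{equation}
The point $\psi(0)$ lies inside $B(1/3)$. By (b) there is $X\in\Lambda^{r+\gamma}$, with compact support, such that $DX=DY$ near $\psi(0)$. Put
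$$
X_j=(S_{\lambda_j}-S_{\lambda_{j-1}})X=\sum_{\lambda_{j-1}<\mu\le\lambda_j}\Delta_\mu X=O_{\lambda_j}(\lambda_j^{c-r}).
$$
Subtracting two consecutive identities \eqref{eq:partial} and using (F2), we obtain
\begin{equation}\label{eq:XY}
DX_j=DY_j+O_{\lambda_j}(\lambda_j^{c-2r})
\end{equation}
on a fixed neighbourhood of $\psi(0)$. In the last two estimates we used that $\lambda_j/\lambda_{j-1}$ grows more slowly than any power of $\lambda_j$.

\medskip

\emph{Step 3. A diffeomorphism of class $\Lambda^{r+\gamma}$.} Choose $J'>J$ large, and for $j\ge J'$ put
$$
\Xi_j=\varphi_j\circ(\id-X_j)\circ\psi_j,\qquad \chi_j=\Xi_{J'}\circ\dots\circ\Xi_{j-1}.
$$
Then $\Xi_j-\id=O_{\lambda_j}(\lambda_j^{c-r})$. By Lemma \ref{lem:comp}, $\chi_j$ converges to a diffeomorphism $\chi$, which is as close to the identity as we wish. Taylor's formula gives
$$
\chi_{j+1}-\chi_j=-M_j\,(X_j\circ\psi_j)+O_{\lambda_j}(\lambda_j^{c-2r}),\qquad M_j=\nabla(\chi_j\circ\varphi_j)\circ\psi_j .
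$$
Both $M_j$ and $\nabla\psi_j$ are $O_{\lambda_{j-1}}(1)$. For $\mu>\lambda_{j-1}$ the term $M_j\,(\Delta_\mu X)\circ\psi_j$ is therefore $O_\mu(\mu^{-r-\gamma})$. Each $\mu$ occurs for at most one $j$, so $\chi\in\Lambda^{r+\gamma}$ by (F1).

\medskip

\emph{Step 4. In the coordinates $\chi$ the structure is almost twice as regular.} The smooth structures $T_j=\psi_j^*\tau$ converge uniformly to $T$ near $0$. We have
$$
\Xi_j^*T_j=\psi_j^*\big((\id-X_j)^*\tau\big),\qquad T_{j+1}=\psi_j^*\big((\Theta_j^{-1})^*\tau\big).
$$
Up to errors $O_{\lambda_j}(\lambda_j^{c-2r})$, the two structures in large parentheses are $-DX_j$ and $-DY_j$. By \eqref{eq:XY}, $T_{j+1}-\Xi_j^*T_j=O_{\lambda_j}(\lambda_j^{c-2r})$ on a fixed neighbourhood of $0$. Pull both structures back by $\chi_{j+1}^{-1}$. Since $\Xi_j\circ\chi_{j+1}^{-1}=\chi_j^{-1}$, we get
$$
(\chi_{j+1}^{-1})^*T_{j+1}-(\chi_j^{-1})^*T_j=O_{\lambda_j}(\lambda_j^{c-2r}).
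$$
By (F1), the limit $T'=(\chi^{-1})^*T$ is of class $\Lambda^{2r-c}$ near $\chi(0)$. It is $k$-flat, because $\chi\in C^{k+1}$. As $r>r_0$, Theorem \ref{thm:ex} provides flat coordinates $\psi'$ of class $C^{r+2}$ for $T'$. Then $\psi'\circ\chi$ is flat for $T$ and belongs to $\Lambda^{r+\gamma}$.
\end{proof}

\begin{proof}[Proof that (a) implies (b)]
Suppose that $\gamma$ is not a gain. By Lemma \ref{lem:gain}, some field $Y$ violates \eqref{eq:gain} for our value of $r$. By the same lemma we may take $Y\in C^{r-N-2}$. After a cutoff and a dilation, $Y$ has compact support and $DY\in C^r$ on $B(2)$. The fields $Y_\mu=\Delta_\mu Y$ then satisfy
$$
Y_\mu=O_\mu(\mu^{N+2-r})\ \text{ on }\R^n,\qquad DY_\mu=O_\mu(\mu^{-r})\ \text{ on }B(1).
$$
For $0<\rho\le1$ put
$$
\kappa(\mu,\rho)=\mu^{r+\gamma}\inf\left\{\|X\|_0 \;:\; X\in C^\infty(B(\rho)),\ \|DX-DY_\mu\|_0\le\mu^{-3r/2}\right\},
$$
with both norms taken on $B(\rho)$. This number is finite and nondecreasing in $\rho$.

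For each $\rho$, it is unbounded in $\mu$. Otherwise we could choose competitors $X_\mu$ with $\|X_\mu\|_0\lesssim\mu^{-r-\gamma}$. By (F1) and (F2), the field $X=\sum\widetilde\Delta_\mu(1_{B(\rho)}X_\mu)$ would belong to $\Lambda^{r+\gamma}$, with $D(Y-X)\in\Lambda^{3r/2}$ near $0$. By Lemma \ref{lem:gain} this remainder would be $D$ of a field in $\Lambda^{3r/2-N-2}\subset\Lambda^{r+\gamma}$, contrary to the choice of $Y$.

\medskip

\emph{Construction of the structure.} Put $\varphi_0=\id$. Given the smooth diffeomorphism $\varphi_{\nu-1}$, let $M_\nu\ge1$ bound the operator $u\mapsto u\circ\varphi_{\nu-1}$ on $\Lambda^{r+\gamma}(\R^n)$. Choose $\mu_\nu\ge\mu_{\nu-1}^2$, starting from a large $\mu_0$, such that
\begin{equation}\label{eq:kappa}
\kappa(\mu_\nu,1/\nu)\ge\nu M_\nu ,
\end{equation}
and define
$$
\varphi_\nu=\varphi_{\nu-1}\circ\big(\id+Y_{\mu_\nu}-Y_{\mu_\nu}(0)\big)^{-1},\qquad T_\nu=(\varphi_\nu^{-1})^*\tau .
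$$
Lemma \ref{lem:comp} applies with $p=r-N-2$. So $\varphi_\nu$ converges to a diffeomorphism $\varphi\in C^{r-N-2}$ fixing $0$, and $T=(\varphi^{-1})^*\tau$ is $k$-flat. Write $\mu=\mu_\nu$. By \eqref{eq:action} we have $\varphi_{\nu-1}^*T_\nu=DY_\mu+O_\mu(\mu^{c-2r})$, and hence $T_\nu-T_{\nu-1}=O_\mu(\mu^{-r})$ on $B(1/2)$. Therefore $T\in C^r$ there. Since $\mu_{\nu+1}\ge\mu^2$, we also have
\begin{equation}\label{eq:near}
\|\varphi_{\nu-1}^*T-DY_\mu\|_1\lesssim\mu^{c-2r}\qquad\text{on }B(1/3).
\end{equation}

\medskip

\emph{The structure $T$ has no flat coordinates $\chi\in\Lambda^{r+\gamma}$ near $0$.} Suppose it has. Composing $\chi$ with an element of $G$, we may assume $\nabla\chi(0)=\nabla\varphi(0)^{-1}$. We extend $\chi$ to $\R^n$ by a cutoff. The maps $h=\chi\circ\varphi_{\nu-1}$ are bounded in $C^{r-N-2}$ uniformly in $\nu$, and $\|h\|_{\Lambda^{r+\gamma}}\lesssim M_\nu$. On a ball $B(\rho)$ independent of $\nu$, the matrix $\nabla h$ is close to $I$ and $h^*\tau=\varphi_{\nu-1}^*T$.

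For large $\nu$ put
$$
\mu'=\mu^{9/10},\qquad h_0=S_{\mu'}h,\qquad w=h-h_0,
$$
and, on $B(\rho)$, put $R=h_0^*\tau$ and $V=(\nabla h_0)^{-1}w$. Then $\nabla h_0$ and $R$ are $O_{\mu'}(1)$, and $\|w\|_2\lesssim(\mu')^{c-r}$. Together with \eqref{eq:near} this gives $\|V\|_1+\|R\|_1\lesssim(\mu')^{c-r}$.

The families $h_0+\varepsilon w$ and $h_0\circ(\id+\varepsilon V)$ agree to first order in $\varepsilon$. Hence $h^*\tau=R+\Lie_VR+O(\|w\|_1^2)$. Moreover $\Lie_VR=DV+O(\|V\|_1\|R\|_1)$. By \eqref{eq:near},
\begin{equation}\label{eq:linearized}
\|DY_\mu-R-DV\|_0\lesssim\mu^{c-9r/5}\qquad\text{on }B(\rho).
\end{equation}

Let $\theta$ be a cutoff function supported inside $B(\rho)$ and equal to $1$ on $B(\rho/2)$. Put $X=\widetilde\Delta_\mu(\theta V)$. Since $\theta R=O_{\mu'}(1)$, we have $\|\widetilde\Delta_\mu(\theta R)\|_0\lesssim\mu^{-\infty}$. So \eqref{eq:linearized} and (F2) give $\|DX-DY_\mu\|_0\le\mu^{-3r/2}$ on $B(\rho/4)$ for large $\nu$.

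It remains to bound $X$. With $t=r+\gamma$ and $u=\theta(\nabla h_0)^{-1}=O_{\mu'}(1)$, the product inequality gives
$$
\|\theta V\|_{\Lambda^t}\lesssim\|u\|_0\|w\|_{\Lambda^t}+\|u\|_{\Lambda^t}\|w\|_0\lesssim M_\nu+(\mu')^t\,M_\nu(\mu')^{-t}\lesssim M_\nu .
$$
Thus $\|X\|_0\lesssim M_\nu\mu^{-r-\gamma}$, which means that $\kappa(\mu_\nu,\rho/4)\lesssim M_\nu$. For large $\nu$ this contradicts \eqref{eq:kappa}.
\end{proof}

\subsection{The case of a full gain, and examples of loss.}

\begin{theorem}\label{thm:rank}
Let $r>r_0$ be non-integer. All $k$-flat $G$-structures of class $C^r$ have local flat coordinates of class $C^{r+1}$ if and only if the dimension of
$$
\g_\xi=\{a\in\R^n : a\otimes\xi\in\g\}
$$
is the same for all real covectors $\xi\ne0$.
\end{theorem}

\begin{proof}
We have $\g_\xi=\ker D(\xi)$. By Theorem \ref{thm:main}, we must show that $1$ is a gain exactly when $D(\xi)$ has constant rank for $\xi\neq0$.

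If the rank is constant, the Moore--Penrose inverse $D(\xi)^\dagger$ is smooth for $\xi\ne0$ and homogeneous of degree $-1$. Let $Y$ have compact support, with $DY\in\Lambda^r$ near $0$. Applying the multiplier $-i(1-\eta(\xi))D(\xi)^\dagger$ to $DY$ gives a field $X$ of class $\Lambda^{r+1}$ near $0$, and $D(X+S_1Y)=DY$.

Suppose the rank is not constant. It is maximal on a dense set, so there are unit covectors $\xi_\nu$ for which the least positive singular value $\sigma_\nu$ of $D(\xi_\nu)$ tends to $0$. Choose unit vectors $v_\nu,w_\nu$ with $D(\xi_\nu)v_\nu=\sigma_\nu w_\nu$ and $D(\xi_\nu)^tw_\nu=\sigma_\nu v_\nu$. Choose powers of two $\mu_\nu\ge\max(4\mu_{\nu-1},1/\sigma_\nu)$, and put
$$
Y=\sum_\nu\sigma_\nu^{-1}\mu_\nu^{-r-1}v_\nu\sin(\mu_\nu\xi_\nu\cdot x),\qquad\text{so that}\quad
DY=\sum_\nu\mu_\nu^{-r}w_\nu\cos(\mu_\nu\xi_\nu\cdot x)\in\Lambda^r .
$$
Assume that $DX=DY$ near $0$ with $X\in\Lambda^{r+1}$. Pair both sides with $\theta\,w_\nu\cos(\mu_\nu\xi_\nu\cdot x)$, where $\theta$ is a test function with small support and integral $2$. For $DY$ we get $\mu_\nu^{-r}(1+o(1))$. For $DX$, an integration by parts gives $O\big((\mu_\nu\sigma_\nu+1)\mu_\nu^{-r-1}\big)=o(\mu_\nu^{-r})$. This is a contradiction.
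\end{proof}

\begin{example}
For a symmetric bilinear form, degenerate or not, $\g_\xi$ is the kernel of the form. For a symplectic form, a volume form and a complex structure, $\dim\g_\xi$ equals $1$, $n-1$ and $0$ respectively. In all these cases a derivative is gained. For a nonzero degenerate $2$-form $\omega$ we have $\g_\xi=\{a:\omega(a,\cdot)\wedge\xi=0\}$. Its dimension jumps when $\xi$ annihilates the kernel of $\omega$, so a full gain is impossible in general.
\end{example}

\begin{example}
Let $\tau=\partial_y\otimes dx$, a nilpotent endomorphism of $\R^2$. Then
$$
DX=(\partial_yX^1,\ \partial_yX^2-\partial_xX^1).
$$
Two integrations in $y$ show that $-1$ is a gain. The equation $DX=(a(x),0)$ is solvable, and every solution satisfies $\partial_y^2X^2=a'(x)$. Pairing with a test function of $y$ shows that $a'$ is as regular as $X$. So no larger number is a gain. By Theorem \ref{thm:main}, flat $(1,1)$-tensors of this type and of class $C^r$ have flat coordinates of class $C^{r-1}$, and the exponent cannot be improved.
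\end{example}

\begin{example}
On $\R^{\ell+2}$, with coordinates $x,y,u_1,\dots,u_\ell$, let $\tau$ be the list of tensors
$$
dx,\quad dy,\quad \partial_{u_i},\quad \omega_i=du_i\wedge dx+du_{i-1}\wedge dy\qquad(1\le i\le\ell,\ u_0=0).
$$
Let $T$ be obtained by adding $a(x)\,dy\wedge dx$ to $\omega_1$, where $a\in C^r$ and $r>\ell$. Up to translations, the flat coordinates of $T$ are the systems $x,y,u_i+v_i(x,y)$ with
$$
\partial_yv_1=a(x),\qquad \partial_yv_i=\partial_xv_{i-1}\quad(i\ge2).
$$
One solution is $v_i=y^ia^{(i-1)}(x)/i!$. Every solution satisfies $\partial_y^\ell v_\ell=a^{(\ell-1)}(x)$. So exactly $\ell-1=n-3$ derivatives are lost if $a$ is no better than $C^r$.
\end{example}

\section{Flat coordinates of low regularity.}\label{sec:low}

It is clear that $k$-flatness is necessary for flat coordinates of class $C^{k+1}$. In fact it is necessary for much rougher coordinates, with a threshold that does not depend on $G$.

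\begin{theorem}\label{thm:low}
Let $T$ be a $G$-structure of class $C^{k+1}$. If $T$ has flat coordinates of class $C^{1,\alpha}$ with $1/3<\alpha\le1$, then it is $k$-flat on their domain.
\end{theorem}

\begin{proof}
We prove $k$-flatness at $0$. After affine changes, the flat coordinates satisfy $\psi(0)=0$ and $\nabla\psi(0)=I$. The continuous vector field $X=(\nabla\psi)^{-1}\psi$ is the Euler field of these coordinates, and $X=x+o(|x|)$. We first show that
\begin{equation}\label{eq:euler}
\Lie_XT=b(T)I
\end{equation}
in the sense of distributions.

Put $\Phi_t=\psi^{-1}\circ(e^t\psi)=\id+u_t$. Then $u_t/t\to X$ uniformly, $\nabla u_t=O(|t|^\alpha)$, and $\Phi_t^*T=T\cdot(e^tI)$. Expand the last identity to second order in $\nabla u_t$. Since $3\alpha>1$, we get
$$
t\,b(T)I=\Lie_{u_t}T+H_t+o(t),\qquad H_t=q(T)(\nabla u_t,\nabla u_t),
$$
where $q(z)$ is a bilinear map depending smoothly on $z$. Thus $H_t/t$ tends to the distribution $b(T)I-\Lie_XT$ as $t\to0$ from either side.

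On the other hand $\Phi_{-t}=\Phi_t^{-1}$, so $(\nabla u_{-t})\circ\Phi_t=-\nabla u_t+O(|t|^{2\alpha})$. For a test function $\theta$, the change of variables $\Phi_t$ gives
$$
\int\theta H_{-t}=\int\theta H_t+O(|t|^{3\alpha}).
$$
The limit of $H_t/t$ therefore equals its own negative. This proves \eqref{eq:euler}.

\medskip

Suppose now that $T=P+O(|x|^{p+1})$, where $P$ is a homogeneous polynomial of degree $p$ and $1\le p\le k$. For $p=1$ this holds because $T(0)=\tau$. Put $W=X-x$. Then \eqref{eq:euler} reads
$$
DW=-x\cdot\nabla T-W\cdot\nabla T-(b(T)-b(0))\nabla W .
$$
Introduce the rescaled quantities
$$
W_\varepsilon=\varepsilon^{-1}W(\varepsilon x),\qquad T_\varepsilon=\varepsilon^{-p}T(\varepsilon x),\qquad b_\varepsilon=\varepsilon^{-p}\big(b(T(\varepsilon x))-b(0)\big).
$$
On compact sets, $W_\varepsilon\to0$ uniformly, $T_\varepsilon\to P$ in $C^1$, and $b_\varepsilon$ is bounded in $C^1$. Hence, as distributions,
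$$
\varepsilon^{-p}DW_\varepsilon=-x\cdot\nabla T_\varepsilon-W_\varepsilon\cdot\nabla T_\varepsilon-b_\varepsilon\nabla W_\varepsilon\ \longrightarrow\ -pP .
$$
Applying $Q$, we obtain $QP=0$. By Lemma \ref{lem:lin}, $P=DZ$ for a smooth field $Z$, which we may replace by its Taylor term of degree $p+1$. Then $(\id-Z)^*T=O(|x|^{p+1})$. This structure satisfies the same hypotheses as $T$, so we can pass from $p$ to $p+1$. After the step $p=k$, the $k$-jet at $0$ is that of $\tau$.
\end{proof}

Theorems \ref{thm:ex}, \ref{thm:main} and \ref{thm:low} combine into the following statement.

\begin{corollary}\label{cor:all}
Let $T$ be a $G$-structure, or a tensor field of constant algebraic type. Assume $T\in C^r$ with $r>r_0$ non-integer, and let $\gamma\ge-N-2$ be a gain of $\g$. The following are equivalent.
\begin{enumerate}[(a)]
\item $T$ is $k$-flat.
\item Near every point, $T$ has flat coordinates of class $C^{1,\alpha}$ for some $\alpha>1/3$.
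\item Near every point, $T$ has flat coordinates of class $\Lambda^{r+\gamma}$.
\end{enumerate}
If $T$ is smooth, these conditions are also equivalent to the existence of smooth flat coordinates.
\end{corollary}

\begin{remark}
For a list of differential forms, class $C^1$ is enough in (b). Indeed, $\Phi_t^*T$ is then a linear combination of the minors of $\nabla u_t$, with components of $T\circ\Phi_t$ as coefficients. A minor of order at least two is the divergence of a field of size $O(|u_t||\nabla u_t|)=o(t)$. So \eqref{eq:euler} still holds, and the rest of the proof is unchanged.
\end{remark}

\section{Origin of the methods, conclusion and open questions.}\label{sec:out}

For structures of high enough regularity, both the existence of flat coordinates and their exact smoothness are governed by the single operator $D$. Let us indicate where the ingredients of the proofs come from.

\medskip

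The first is the theory of constant coefficient systems. It also enters the earlier proofs of the smooth theorem, which decompose the pseudogroup of the structure and apply the Ehrenpreis--Malgrange theorem to the abelian pieces, see \cite{Gol}. We apply it to $D$ itself, and no decomposition is needed. It matters that the model is flat: for other homogeneous models, formal equivalence need not imply equivalence \cite{GuS}.

The second is the Nash--Moser iteration. Webster \cite{Web} proved the Newlander--Nirenberg theorem by such a scheme, in which the integrability condition makes the error quadratic, as Lemma \ref{lem:quad} does here. Obtaining exact H\"older exponents by splitting the data into frequency pieces is an idea of H\"ormander \cite{H2}. The passage between a diffeomorphism and the sum of its increments in Section \ref{sec:opt}, and the unknown $V$ used there, are in the spirit of Alinhac's paracomposition \cite{Ali}. In our argument the sharp linear hypothesis is applied only once, after a rough iteration has converged. This is why it can be purely qualitative, with no control on the size of the neighbourhood. The linear part of Theorem \ref{thm:rank} is a local H\"older counterpart of the known characterization of constant rank operators by $L^p$ estimates \cite{GR}.

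The third is the use of an Euler vector field to produce normal forms, for which see \cite{Mei}. Theorem \ref{thm:low} is a relative of the theorem of Calabi and Hartman \cite{CH} on the smoothness of isometries. The difference is that the given coordinates need not be smooth, and may have to be replaced. The exponent $1/3$ comes from a cubic error term, as in the proof of energy conservation for the Euler equations \cite{CET}.

\medskip

Three questions remain. We have not estimated the threshold $r_0$, so our theorems do not replace the known results in low regularity for particular structures, such as those of \cite{BDMT} for degenerate metrics. We have no closed formula for the best gain when the rank of $D(\xi)$ is not constant, although this is now a purely linear problem. Finally, we do not know whether Theorem \ref{thm:low} holds for every $G$ with coordinates of class $C^1$.

\end{document}
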